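\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\usepackage{titlesec}
\titleformat{\section}{\normalfont\Large\bfseries\centering}{\thesection}{1em}{}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{\MakeUppercase{On the Entropy of Differential Equations Whose Solutions Are Meromorphic Functions of Time}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{§ 1.}

Consider a system of differential equations with polynomial right-hand sides,
\begin{equation}
\frac{dx_1}{dt}=X_1(x_1,\dots,x_N),\quad\dots,\quad \frac{dx_N}{dt}=X_N(x_1,\dots,x_N).
\end{equation}
The equations of a heavy rigid body are of this kind, with $N=6$. Kowalevski\footnote{Acta Math.\ 12 (1889), 177--232; English translation by G.~Hesketh, arXiv:2603.07154.} asked for which bodies their solutions are meromorphic in the whole plane of the variable $t$, and found her integrable case in this way. Her question has since become the standard test for regular motion. The link between the test and the real motion has been established mainly in two situations:
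\begin{enumerate}
\item Explicit families, in which the meromorphic cases are first listed and then integrated. This is the work of Kowalevski and Lyapunov on the top, and of Adler and van Moerbeke on many other systems.
\item Perturbations of integrable systems, in which the solutions are seen to branch through the same mechanism that destroys the integrals or splits the separatrices. This is the work of Kozlov, Ziglin, and Goriely and Tabor.\footnote{V.~V.~Kozlov, J.\ Appl.\ Math.\ Mech.\ 42 (1978), and \textit{Symmetries, Topology and Resonances in Hamiltonian Mechanics}, Springer, 1996; S.~L.~Ziglin, J.\ Appl.\ Math.\ Mech.\ 45 (1981); A.~Goriely and M.~Tabor, Physica D 85 (1995).}
\end{enumerate}
Elsewhere the evidence is largely numerical. Chaotic solutions are observed to have complicated singularities near the real axis, at a distance related to their Lyapunov exponents.\footnote{U.~Frisch and R.~Morf, Phys.\ Rev.\ A 23 (1981); Y.~F.~Chang, M.~Tabor and J.~Weiss, J.\ Math.\ Phys.\ 23 (1982); D.~Sigeti, Physica D 82 (1995).}

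Meromorphic solutions do not guarantee algebraic first integrals, as the first Painlev\'e equation shows. The question that remains is the one on which the test rests. \textit{Can a system whose solutions are meromorphic be chaotic?} We shall prove that it cannot, in any dimension, and we shall bound the distance from the real axis at which a chaotic solution must cease to be meromorphic.

We use the following notation:
\begin{itemize}
\item $M$ is a complex manifold of dimension $N$, and $\varphi_t$ is the flow of a holomorphic vector field $X$ on $M$;
\item $\Lambda\subset M$ is a compact set, invariant under $\varphi_t$ for all real $t$;
\item $f=(f^1,\dots,f^s):M\to\C^s$ is a holomorphic map, injective on $\Lambda$, whose components serve as coordinates;
\item $f_x(t)=f(\varphi_tx)$ is the \textit{solution} issuing from $x$;
\item for $x\in\Lambda$, the number $\tau(x)\in(0,\infty]$ is the half-width of the largest strip $|\Im t|<\tau$ to which all components of $f_x$ continue as meromorphic functions.
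\end{itemize}
For the system (1) we take $M=\C^N$ and let $f$ be the identity. The general setting also covers rational and real-analytic equations, periodic forcing, and regular level manifolds of first integrals. Entropy always refers to the time-one map and to natural logarithms.

\medskip
\noindent\textbf{Theorem A.} \textit{Let $\mu$ be an ergodic invariant probability measure on $\Lambda$ with entropy $h>0$. Then, for $\mu$-almost every $x$,}
\begin{equation}
h\,\tau(x)\le \frac{(N-1)\pi}{4}.
\end{equation}
\textit{In particular, if all solutions on $\Lambda$ are meromorphic for $|\Im t|<\tau$, the topological entropy of $\Lambda$ is at most $(N-1)\pi/4\tau$.}

\medskip
\noindent\textbf{Theorem B.} \textit{Let $M$ be connected. Suppose that $f_x$ is meromorphic in $\C$ for a set of points $x$ that is not pluripolar; for (1), a set of real initial values of positive Lebesgue measure suffices. Then every solution is meromorphic in $\C$, and every compact invariant set $\Lambda$ as above has zero topological entropy.}

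\medskip
No first integral, invariant volume or hyperbolicity is assumed, and nothing is assumed about the number of poles or the growth of the solutions. The constant in (2) is the best possible for every odd $N\ge3$. For $N=3$ it is the best possible even among quadratic systems (§ 8).

The closest results known to us concern continuation without poles. Lempert and Sz\H{o}ke\footnote{Math.\ Ann.\ 290 (1991), 689--712.} bound the curvature from below, and hence the entropy of a geodesic flow from above, in terms of the radius of its Grauert tube. Parker, Cao, Avdoshkin, Scaffidi and Altman\footnote{Phys.\ Rev.\ X 9 (2019), 041017.} relate the growth rate of observables to imaginary-time singularities of correlation functions. Theorem A was suggested by the examples of Demailly, C\oe ur\'e--Loeb and Zaffran,\footnote{See D.~Zaffran, Math.\ Ann.\ 341 (2008), and the references there.} in which the suspension of an automorphism with exponential growth carries few holomorphic functions. In a different direction, zero entropy has recently been proved for geodesic flows with a complete set of analytic integrals.\footnote{X.~Chen and X.~Jiang, arXiv:2610.14065; F.~Liu, X.~Liu and X.~Zhang, arXiv:2610.16640.}

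The proof combines three classical devices. The first is the mapping of a strip of complex time onto a disc, used by Poincar\'e and Sundman. The second is Pad\'e approximation with a denominator of small degree, as in the theorem of Montessus de Ballore. Together they show that a meromorphic solution is approximated on $[-T,T]$ by rational functions of its initial value, of degree about $e^{\pi T/2\tau}$. The third is the principle of Gromov and Yomdin that degree bounds entropy. The proof of Theorem A occupies §§ 2--6, and that of Theorem B is in § 7.

\section*{§ 2.}
\setcounter{equation}{0}

We first collect the known results that will be needed. The norm $\|\cdot\|$ on $\C^s$ is the maximum norm.

\textbf{1°.} Let $\mu$ be ergodic for the flow, with entropy $h$. The map $\varphi_c$ has entropy $ch$ for $c>0$, and it is ergodic for all but countably many $c$. Replacing $X$ by $cX$ does not change the product $h\,\tau(x)$. We may therefore suppose that $\varphi_1$ is ergodic.

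Let $\nu(n,\varepsilon)$ be the least number of balls of radius $\varepsilon$, for the distance $\max_{0\le j<n}\|f_x(j)-f_y(j)\|$ on $\Lambda$, that cover a set of measure at least $\frac12$. A theorem of Katok\footnote{Publ.\ Math.\ IH\'ES 51 (1980), 137--173, Theorem 1.1.} states that
\[
h=\lim_{\varepsilon\to0}\ \liminf_{n\to\infty}\frac1n\log\nu(n,\varepsilon).
\]
Call $x$ and $y$ \textit{$(T,\varepsilon)$-separated} if $\|f_x(t)-f_y(t)\|>\varepsilon$ for some $t\in[-T,T]$. A maximal separated subset of a set $E$ gives a covering of $\varphi_{-T}E$ by balls of radius $2\varepsilon$, with $n=2T+1$. Hence:

\textit{For every $0<h'<h$ there is $\varepsilon>0$ such that, for all large integers $T$, every Borel set of measure at least $\frac12$ contains $\lceil e^{2Th'}\rceil$ points that are pairwise $(T,\varepsilon)$-separated.}

\textbf{2°.} Give the unit disc the hyperbolic metric $2|dw|/(1-|w|^2)$. A point at distance $d$ from the origin satisfies $1-|w|\ge e^{-d}$. The density of the hyperbolic metric of a plane domain decreases when the domain is enlarged. At the centre of a disc of radius $\rho$ it is $2/\rho$. On the axis of the strip $|\Im t|<\tau$ it is $\pi/2\tau$. At the centre of the rectangle
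\[
\Pi(\ell,\tau)=\{|\Re t|<\ell,\ |\Im t|<\tau\}
\]
it tends to $\pi/2\tau$ as $\ell\to\infty$.

\textbf{3°.} Let $\psi$ map the unit disc conformally onto a domain $\Omega$, with $\psi(0)=0$. Koebe's theorems give
\begin{equation}
|\psi(w)|\le\frac{|\psi'(0)|\,|w|}{(1-|w|)^2},\qquad
(1-|w|^2)|\psi'(w)|\ge\frac14|\psi'(0)|(1-|w|)^2 .
\end{equation}
Applied after an automorphism of the disc, they also give, for $|v|<1$ and $p\notin\Omega$,
\begin{equation}
|\psi(w)-\psi(v)|\ge\frac18(1-|w|^2)|\psi'(w)|\,|w-v|,\qquad
|\psi(w)-p|\ge\frac14(1-|w|^2)|\psi'(w)| .
\end{equation}

\section*{§ 3.}
\setcounter{equation}{0}

Rational functions of low degree cannot distinguish many points. The following lemma makes this precise. It takes the place of Gromov's estimate for the volume of a graph,\footnote{\textit{On the entropy of holomorphic maps}, Enseign.\ Math.\ 49 (2003). See also Y.~Yomdin, Israel J.\ Math.\ 57 (1987).} and it rests on the familiar fact that a matrix close to the identity has full rank.

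\medskip
\noindent\textbf{Lemma 1.} \textit{Let $\xi_1,\dots,\xi_L\in\C^d$, and let $A_\nu,B_\nu$ $(\nu=1,\dots,I)$ be polynomials on $\C^d$ of degree at most $\Delta$. Suppose that at all these points $A_\nu\ne0$ and $R_\nu=B_\nu/A_\nu$ has modulus at most $K$. Suppose also that for each $i\ne j$ there is a $\nu$ with $|R_\nu(\xi_i)-R_\nu(\xi_j)|\ge\varepsilon$. Then}
\[
L\le(1+kI\Delta)^d,\qquad\text{\textit{where}}\quad k=\lceil 2\gamma^{-2}\log 2L\rceil,\quad \gamma=\frac{\varepsilon}{1+K^2}.
\]

\textit{Proof.} Let $e_{\nu i}\in\C^2$ be the vector $(A_\nu(\xi_i),B_\nu(\xi_i))$ divided by its Hermitian length. Put
\[
\Gamma_{ij}=\prod_{\nu=1}^I\langle e_{\nu i},e_{\nu j}\rangle^k,
\]
the scalar product being linear in its first argument. Then $\Gamma_{ii}=1$, and
\[
|\langle e_{\nu i},e_{\nu j}\rangle|^2=1-\frac{|R_\nu(\xi_i)-R_\nu(\xi_j)|^2}{(1+|R_\nu(\xi_i)|^2)(1+|R_\nu(\xi_j)|^2)} .
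\]
So $|\Gamma_{ij}|\le(1-\gamma^2)^{k/2}\le1/2L$ for $i\ne j$, and $\Gamma$ is invertible.

Multiply the $i$th row by the $k$th powers of the $I$ lengths by which we divided. The $j$th column then consists of the values at $\xi_1,\dots,\xi_L$ of the polynomial
\[
\prod_{\nu}\big\langle (A_\nu(\xi),B_\nu(\xi)),\,e_{\nu j}\big\rangle^k ,
\]
whose degree is at most $kI\Delta$. These $L$ polynomials are therefore linearly independent, in a space of dimension at most $(1+kI\Delta)^d$. \hfill$\square$

\section*{§ 4.}
\setcounter{equation}{0}

We now attach to most solutions a long domain in which their poles are under control. Let $\mu$ be as in Theorem A.

By compactness, for every sufficiently small $\tau_0\in(0,1)$ there is $K\ge1$ such that each $f_x$, $x\in\Lambda$, is holomorphic on $|\Im t|\le2\tau_0$ and satisfies there
\begin{equation}
\|f_x\|\le K,\qquad\|f_x'\|\le K .
\end{equation}
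Fix such a $\tau_0$. Let $G(\ell,\sigma,m)$ be the set of $x\in\Lambda$ for which there is a monic polynomial $q$ with the following properties:
\begin{itemize}
\item its degree is at most $m$;
\item its roots lie in the closure of $\Pi(\ell,\sigma)$ and satisfy $|\Im t|\ge2\tau_0$;
\item $qf_x$ continues holomorphically to $\Pi(\ell,\sigma)$, with $\|qf_x\|\le m$.
\end{itemize}
These sets are closed, by Montel's theorem, and they increase with $m$. If $\tau(x)>\sigma$, then $x\in\bigcup_mG(\ell,\sigma,m)$ for every integer $\ell$. Conversely, this property implies $\tau(x)\ge\sigma$. Thus $\tau(x)$ is a Borel function. Being invariant, it is almost everywhere equal to a constant $\tau_\mu\le\infty$.

Since $\tau_0$ may be taken as small as we please, it is enough to prove that
\begin{equation}
h\le\frac{(N-1)\pi}{4\tau}\qquad\text{whenever}\quad \tau_0\le\tau<\tau_\mu-\tau_0 .
\end{equation}
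Fix such a $\tau$, and make the following choices in order.

\textbf{1°.} Take $0<h'<h$, take the corresponding $\varepsilon$ from § 2, and put $\delta=\min(\tau_0,\varepsilon/8K)$.

\textbf{2°.} The zeros of $X$ have measure zero, because $\mu$ is ergodic and $h>0$. Near any other point there are holomorphic coordinates $(u,\xi)\in\C\times\C^{N-1}$ in which $X=\partial/\partial u$. We can therefore cover a set of measure at least $\frac34$ by finitely many \textit{boxes}
\[
|u|<\delta',\quad\|\xi\|<1\qquad(\delta'\le\delta),
\]
each with a chart that is defined on a neighbourhood of $|u|\le\delta'$, $\|\xi\|\le2$.

\textbf{3°.} Take $0<\eta<\frac12$. Take $\ell\ge2$ so large that the hyperbolic density at the centre of $\Pi(\ell-1,\tau)$ is at most $\pi/2\tau+\eta$. Then take $m$ so large that $G=G(\ell+1,\tau+\tau_0,m)$ has measure at least $1-\eta/4$.

\textbf{4°.} Finally, let $T$ be a large integer, and put
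\[
n=m(2T+1),\qquad \kappa=\frac{\pi}{2\tau}+\eta+\frac{6\eta}{\tau_0},\qquad\vartheta=e^{-\kappa T},\qquad r=1-\frac\vartheta2 .
\]
From now on $C$ denotes positive constants, not always the same. They may depend on all the choices 1°--3°, but not on $T$ or on the solution considered.

Let $J(x)$ be the set of integers $j\in[-T,T]$ with $\varphi_jx\notin G$. The mean of $|J(x)|$ is at most $(2T+1)\eta/4$. Hence
\begin{equation}
|J(x)|\le\eta(2T+1)
\end{equation}
on a set of measure at least $\frac34$. Let $E$ be the set of points that satisfy (3), lie in one of the boxes, and have $\tau(x)=\tau_\mu$. Its measure is at least $\frac12$.

To a set $J$ satisfying (3) we attach the domain
\[
\Omega=\Pi(T+\ell,\tau_0)\ \cup\bigcup_{|j|\le T,\ j\notin J}\big(j+\Pi(\ell,\tau)\big).
\]
It is simply connected, since it retracts along vertical segments onto a real interval. Let $\psi$ map the unit disc conformally onto $\Omega$ with $\psi(0)=0$, and let $w(t)$ be the inverse map. These maps are fixed once $J$ is given. Schwarz's lemma and § 2, (2) give $\tau_0\le|\psi'(0)|\le4\tau$.

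Consider the hyperbolic density of $\Omega$ at a point of $[-T,T]$. It is at most $\pi/2\tau+\eta$ within distance $\frac12$ of an integer $j\notin J$, $|j|\le T$. The remaining points have total length at most $3\eta T$, and at them it is at most $2/\tau_0$. The hyperbolic distance from $0$ to any point of $[-T,T]$ is therefore at most $\kappa T$, and so
\begin{equation}
|w(t)|\le1-\vartheta\qquad(-T\le t\le T).
\end{equation}

Since $|\psi|\le CT$, Cauchy's inequality gives $|\psi'|\le CT/\vartheta$ on $|w|\le r$. If $t\in[-T,T]$ and $t'\in\Omega$, then either $|w(t)-w(t')|\ge\vartheta/2$, or the segment from $w(t)$ to $w(t')$ lies in $|w|\le r$. In both cases
\begin{equation}
|w(t)-w(t')|\ge e^{-CT}\min(1,|t-t'|).
\end{equation}

Now let $x\in E$ have coordinates $(u,\xi)$ in one of the boxes, and let $J=J(x)$. We shift the time by putting
\[
F_x(t)=f_x(t-u).
\]
This function is meromorphic in $\Omega$. Near $t=0$ it equals $f(t,\xi)$, with $f$ written in the coordinates of the box. Its germ thus depends only on the $N-1$ variables $\xi$.

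\medskip
\noindent\textbf{Lemma 2.} \textit{There is a monic polynomial $b(w)$ of degree at most $n$, with roots in the unit disc, such that $g=b\cdot(F_x\circ\psi)$ is holomorphic in the disc and}
\[
\|g(w)\|\le e^{CT^2}\quad(|w|\le r),\qquad |b(w(t))|\ge e^{-CT^2}\quad(-T\le t\le T).
\]

\textit{Proof.} For $|j|\le T$, $j\notin J$, let $q_j$ be the polynomial which shows that $\varphi_jx\in G$. Put
\[
Q(t)=\prod_j q_j(t-j-u).
\]
This polynomial has degree at most $n$. Its roots $p$ satisfy $|\Im p|\ge\tau_0$ and $|p|\le CT$. On the rectangle $j+\Pi(\ell,\tau)$ we have $\|q_j(t-j-u)F_x(t)\|\le m$. On $\Pi(T+\ell,\tau_0)$ we have $\|F_x\|\le K$. Hence $QF_x$ is holomorphic in $\Omega$ and is bounded there by $\max(m,K)(CT)^n\le e^{CT^2}$.

Let $b(w)=\prod(w-w(p))$, where $p$ runs over the roots of $Q$ that lie in $\Omega$, counted with multiplicity. Then
\[
g(w)=(QF_x)(\psi(w))\ \prod_{p\in\Omega}\frac{w-w(p)}{\psi(w)-p}\ \prod_{p\notin\Omega}\frac1{\psi(w)-p}.
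\]
For $|w|\le r$, formula (1) of § 2 gives $(1-|w|^2)|\psi'(w)|\ge\tau_0\vartheta^2/16$. By formula (2) of § 2, each factor in the two products then has modulus at most $e^{CT}$. There are at most $n\le CT$ factors, which proves the first inequality. The second follows from (5), because $|t-p|\ge\tau_0$ for real $t$. \hfill$\square$

\section*{§ 5.}
\setcounter{equation}{0}

The polynomial $b$ depends on the solution in a way that we do not control. We now replace it by a Pad\'e denominator, which is a polynomial in the initial value.

Fix a box and a set $J$. Let $S'$ be a finite set of points of $E$ that lie in this box and have $J(x)=J$. Put
\[
D=\lceil T^4/\vartheta\rceil ,
\]
so that $n\le D$ for large $T$. Consider one component of $F_x\circ\psi$, and write it as
\[
y(w)=\sum_{k\ge0}c_k(\xi)\,w^k .
\]
By § 2, (1) we have $|\psi(w)|\le16\tau|w|$ for $|w|\le\frac12$. So $f(\psi(w),\xi)$ is holomorphic and bounded for $\|\xi\|\le2$ and for $w$ in a disc whose radius does not depend on $T$. Therefore $c_k$ is holomorphic on $\|\xi\|\le2$, with $|c_k|\le C^{k+1}$.

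For $k\le D+n$, truncate the Taylor series of $c_k$ at a degree $CD$, with $C$ large. On $\|\xi\|\le1$ the homogeneous term of degree $j$ is at most $2^{-j}C^{k+1}$. We thus obtain polynomials $\tilde c_k$ of degree at most $CD$ with
\begin{equation}
|c_k-\tilde c_k|<\frac{e^{-D}}{n+1}\qquad(\|\xi\|\le1,\quad k\le D+n).
\end{equation}
Adding a constant to $\tilde c_D$ adds a multiple of the identity to the matrix
\[
\big(\tilde c_{D+i-j}(\xi)\big)_{i,j=1,\dots,n}.
\]
By a small addition of this kind, which preserves (1), we make the matrix invertible at every point of the finite set $S'$.

Let $a_0(\xi)$ be its determinant, and let $a_1(\xi),\dots,a_n(\xi)$ be the polynomials given by Cramer's rule as the solution of
\[
\sum_{j=0}^na_j\,\tilde c_{D+i-j}=0\qquad(i=1,\dots,n).
\]
Put $A(\xi,w)=\sum a_j(\xi)w^j$. Let $B(\xi,w)$ be the sum of the terms of degree at most $D$ in $w$ in the product $A(\xi,w)\sum\tilde c_k(\xi)w^k$. Then
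\begin{equation}
\deg_\xi A,\ \deg_\xi B\ \le\ CnD\ \le\ CT^5e^{\kappa T}.
\end{equation}
We carry out this construction for each of the $s$ components.

The denominators $A$ may vanish near the real interval. To avoid their zeros we use the $sn+1$ grids
\[
\mathcal T_i=\Big\{\delta\Big(j+\frac{i}{sn+1}\Big):\ j\in\mathbb Z\Big\}\cap[-T,T]\qquad(i=0,\dots,sn).
\]

\noindent\textbf{Lemma 3.} \textit{Let $T$ be large. For each $x\in S'$ there is a grid $\mathcal T_i$ such that, for every $t\in\mathcal T_i$ and every component, $A(\xi,w(t))\neq0$ and}
\[
\Big|\,y(w(t))-\frac{B(\xi,w(t))}{A(\xi,w(t))}\Big|\le e^{-T^3}.
\]

\textit{Proof.} Fix $x$ and a component. Divide $A$ and $B$ by $\max_j|a_j(\xi)|$, which is not zero. By (1) and the definition of $A$ and $B$, the Taylor coefficients of $Ay-B$ of order at most $D+n$ have modulus at most $e^{-D}$.

Take $b$ from Lemma 2, and let $g=by$. The function
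\[
Z=b\,(Ay-B)=Ag-bB
\]
is holomorphic in the unit disc. The moduli of the coefficients of $b$ have sum at most $2^n$. So the coefficients of $Z$ of order at most $D+n$ are at most $2^ne^{-D}$.

The polynomial $bB$ has degree at most $D+n$. So the coefficient of $Z$ of any order $k>D+n$ is that of $Ag$, and it is at most $e^{CT^2}r^{-k}$. Since $(1-\vartheta)/r\le1-\vartheta/2$, we obtain for $|w|\le1-\vartheta$
\[
|Z(w)|\le(D+n+1)\,2^ne^{-D}+e^{CT^2}\,\frac2\vartheta\,e^{-D\vartheta/2}\le e^{-T^4/3}.
\]
By § 4, (4) and the lower bound for $b$, it follows that
\begin{equation}
|Ay-B|\le e^{-T^4/4}\qquad\text{at }w=w(t),\quad -T\le t\le T .
\end{equation}

It remains to bound $A$ from below. Write $A=a\prod(w-v)$. Its largest coefficient has modulus $1$, so $|a|\prod(1+|v|)\ge1$. For $|w|\le1$ we have $|w-v|/(1+|v|)\ge\frac13\min(1,|w-v|)$. Hence
\begin{equation}
|A(w)|\ge3^{-n}\prod_v\min(1,|w-v|)\qquad(|w|\le1).
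\end{equation}

The points of all the grids together are at mutual distance at least $\delta/(sn+1)$. By § 4, (5), their images $w(t)$ are at mutual distance at least $2\rho$, where $\rho=e^{-CT}$. A root $v$ is therefore at distance less than $\rho$ from at most one of these images.

The $s$ denominators have at most $sn$ roots in all, and there are $sn+1$ grids. So for some grid every image is at distance at least $\rho$ from every root. On this grid (4) gives $|A|\ge(\rho/3)^n\ge e^{-CT^2}$, and the lemma follows from (3). \hfill$\square$

\section*{§ 6.}
\setcounter{equation}{0}

We can now prove Theorem A. By § 2, for large $T$ the set $E$ contains a set $S$ of $\lceil e^{2Th'}\rceil$ points that are pairwise $(T,\varepsilon)$-separated.

First divide $S$ into sets $S'$ according to the box and the set $J(x)$. By § 4, (3), there are at most $Ce^{(2T+1)H(\eta)}$ of them, where
\[
H(\eta)=-\eta\log\eta-(1-\eta)\log(1-\eta).
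\]
For each $S'$ construct the polynomials of § 5. Then divide $S'$ into at most $sn+1$ sets $S''$, according to the grid given by Lemma 3.

Let $x$ and $\tilde x$ be distinct points of one set $S''$. There is a time $t\in[-T,T]$ with $\|f_x(t)-f_{\tilde x}(t)\|>\varepsilon$. Choose a point $t'$ of the grid with $|t'-t|\le\delta$. By § 4, (1),
\[
\|F_x(t')-f_x(t)\|\le2K\delta\le\frac\varepsilon4 ,
\]
and the same holds for $\tilde x$. Hence $\|F_x(t')-F_{\tilde x}(t')\|>\varepsilon/2$.

Consider the rational functions
\[
\xi\longmapsto\frac{B(\xi,w(t'))}{A(\xi,w(t'))}
\]
on $\C^{N-1}$, one for each component and each point $t'$ of the grid. They are the same for all points of $S''$, and there are at most $CT$ of them. By Lemma 3 they are bounded by $K+1$ on $S''$, and any two points of $S''$ give values differing by at least $\varepsilon/4$ for one of them.

Lemma 1 applies with $d=N-1$, $I\le CT$, $k\le CT$, and with $\Delta$ bounded by § 5, (2). It gives
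\[
|S''|\le\big(CT^7e^{\kappa T}\big)^{N-1}.
\]
Summing over all the sets $S''$, we find
\[
e^{2Th'}\le CT\,e^{(2T+1)H(\eta)}\big(CT^7e^{\kappa T}\big)^{N-1}.
\]
Let $T\to\infty$. Then
\[
2h'\le2H(\eta)+(N-1)\Big(\frac\pi{2\tau}+\eta+\frac{6\eta}{\tau_0}\Big).
\]
Now let $\eta\to0$ and $h'\to h$. This proves § 4, (2), and with it the inequality $h\,\tau_\mu\le(N-1)\pi/4$.

By the variational principle, the topological entropy of $\Lambda$ is the supremum of the entropies of its ergodic measures. This gives the last assertion of Theorem A. \hfill$\square$

\section*{§ 7.}
\setcounter{equation}{0}

To obtain Theorem B we must pass from many meromorphic solutions to all of them. This step is a theorem of Hartogs type, in the tradition of Levi and Rothstein, and we include a short proof.

Fix a component of the solution, and write it as
\[
f^i_x(t)=\sum_kc_k(x)\,t^k,\qquad c_k=\frac{X^kf^i}{k!}.
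\]
The functions $c_k$ are holomorphic on $M$, and $|c_k|\le C^{k+1}$ on each compact set. Let $R_p(x)$ be the radius of the largest disc about $t=0$ in which $f^i_x$ is meromorphic with at most $p$ poles. As $p\to\infty$ these radii increase to the radius of meromorphy $R_\infty(x)$. Hadamard's theorem on polar singularities\footnote{\textit{Essai sur l'\'etude des fonctions donn\'ees par leur d\'eveloppement de Taylor}, J.\ Math.\ Pures Appl.\ (4) 8 (1892).} states that
\begin{equation}
U_p(x):=\limsup_{k\to\infty}\frac1{pk}\log\Big|\det\big(c_{k+a+b}(x)\big)_{0\le a,b<p}\Big|=-\frac1p\sum_{j=0}^{p-1}\log R_j(x).
\end{equation}
The right-hand side shows that $U_p$ decreases to $-\log R_\infty$.

The left-hand side shows that $U_p$ is the upper limit of a sequence of plurisubharmonic functions that is locally bounded above; here we admit the constant $-\infty$. Its upper semicontinuous regularisation $U_p^*$ is therefore plurisubharmonic. By the theorem of Bedford and Taylor on negligible sets,\footnote{Acta Math.\ 149 (1982), 1--40, Theorem 7.1.} $U_p^*=U_p$ outside a pluripolar set.

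Let $U$ be the decreasing limit of the functions $U_p^*$. It is plurisubharmonic, and $U\ge-\log R_\infty$, with equality outside a pluripolar set. If $R_\infty=\infty$ on a set that is not pluripolar, then $U=-\infty$ on such a set. Since $M$ is connected, $U$ is then identically $-\infty$, and $R_\infty=\infty$ everywhere.

Thus all solutions are meromorphic in $\C$. Theorem A, with $\tau$ arbitrarily large, shows that $\Lambda$ has zero topological entropy. A subset of $\R^N$ of positive Lebesgue measure is not pluripolar in $\C^N$, so Theorem B is proved. \hfill$\square$

\medskip
We note three consequences for real polynomial systems.

\textbf{1°.} Suppose that a hyperbolic periodic orbit has a transverse homoclinic orbit. By the Birkhoff--Smale theorem there is a compact invariant set of positive entropy. Hence, for Lebesgue-almost every real initial value, the solution is \textit{not} meromorphic in $\C$. This holds however far the initial value lies from the homoclinic orbit. Thus meromorphic solutions exclude transverse homoclinic orbits without any hypothesis of closeness to an integrable system.

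\textbf{2°.} Suppose that the solutions are meromorphic in $\C$, and that the flow preserves a smooth volume on a compact invariant manifold. By Pesin's formula, applied in both directions of time, all Lyapunov exponents on this manifold vanish almost everywhere.

\textbf{3°.} For a heavy rigid body, a regular common level of the three classical integrals is a compact manifold of dimension three, and we may take its complexification as $M$. For any body and any ergodic measure of entropy $h>0$ on such a level, almost every motion ceases to be meromorphic in a strip of half-width at most $\pi/2h$. The same bound holds for every polynomial system in three variables, such as that of Lorenz.

\section*{§ 8.}
\setcounter{equation}{0}

It remains to exhibit systems for which the bound of Theorem A is reached. Consider the quadratic equations on $\C^3$
\begin{equation}
\frac{dP}{dt}=\frac{P^2-Q}{12}-3,\qquad\frac{dQ}{dt}=\frac{PQ-R}{3},\qquad\frac{dR}{dt}=\frac{PR-Q^2}{2}.
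\end{equation}
Without the term $-3$ these are Ramanujan's equations for the Eisenstein series $E_2,E_4,E_6$, with respect to the derivation $(2\pi i)^{-1}d/dz$. We use them to express the classical description of the modular geodesic flow by lattices.

A geodesic of unit speed in the upper half-plane has the form $z(t)=g(ie^t)$ with $g\in PSL_2(\R)$. Put $\lambda=2\pi i\,z'$ and $\sigma=z''/z'$. Then $\lambda'=\sigma\lambda$, and the Schwarzian derivative is $\sigma'-\frac12\sigma^2=-\frac12$. Define
\begin{equation}
P=\lambda E_2(z)+6\sigma,\qquad Q=\lambda^2E_4(z),\qquad R=\lambda^3E_6(z).
\end{equation}
Ramanujan's equations give
\begin{align*}
P'&=\sigma(P-6\sigma)+\tfrac1{12}\big((P-6\sigma)^2-Q\big)+6\sigma'=\tfrac1{12}(P^2-Q)+6\big(\sigma'-\tfrac12\sigma^2\big),\\
Q'&=2\sigma Q+\tfrac13\big((P-6\sigma)Q-R\big)=\tfrac13(PQ-R),\\
R'&=3\sigma R+\tfrac12\big((P-6\sigma)R-Q^2\big)=\tfrac12(PR-Q^2).
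\end{align*}
So (2) is a solution of (1).

Replace $z$ by $(az+b)/(cz+d)$, with a matrix in $SL_2(\mathbb Z)$. Then $Q$ and $R$ do not change. The terms $\lambda E_2$ and $6\sigma$ change by $+12cz'/(cz+d)$ and $-12cz'/(cz+d)$, so $P$ does not change either. Conversely, $Q$ and $R$ are constant multiples of the invariants $g_2,g_3$ of the lattice $\lambda^{-1/2}(\mathbb Z+z\mathbb Z)$. They therefore determine $(z,z')$ up to the modular group.

Formulas (2) thus give a continuous injection of $PSL_2(\mathbb Z)\backslash PSL_2(\R)$ into $\C^3$, which carries the geodesic flow to the real flow of (1). Since $ie^t$ lies in the upper half-plane for $|\Im t|<\pi/2$, all these solutions are holomorphic in that strip.

The geodesics whose endpoints have partial quotients at most $a$ generate a compact invariant set $\Lambda_a$. By the coding of geodesics by continued fractions\footnote{C.~Series, J.\ London Math.\ Soc.\ (2) 31 (1985), 69--80.} and Bowen's formula, its entropy $h_a$ is the Hausdorff dimension of the set of such endpoints. By Jarn\'{\i}k's theorem, $h_a\to1$ as $a\to\infty$. Hence
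\[
h_a\cdot\frac\pi2\ \longrightarrow\ \frac\pi2=\frac{(3-1)\pi}{4},
\]
and the constant of Theorem A cannot be lowered for $N=3$.

For $N=2k+1$, take the geodesic flow of a closed manifold of dimension $k+1$ and curvature $-1$. Its entropy is $k$. For every $\tau<\pi/2$ its Grauert tube of radius $\tau$ exists and is a Stein manifold, and each geodesic $\gamma$ continues to a holomorphic map of $|\Im t|<\tau$ into this tube.\footnote{Lempert and Sz\H{o}ke, cited above; R.~Sz\H{o}ke, Math.\ Ann.\ 291 (1991), 409--428.} Let $e$ be a holomorphic embedding of the tube in a complex vector space. The map
\[
f=\big(e(\gamma(0)),\ (e\circ\gamma)'(0)\big)
\]
is injective and real-analytic on the unit tangent bundle, so it extends holomorphically to a complexification $M$ of dimension $N$. The solutions are holomorphic for $|\Im t|<\tau$, and $k\tau$ is as close as we please to $(N-1)\pi/4$.

The system (1) also marks a limit of the result. Along the solutions (2), the quotient $1728\,Q^3/(Q^3-R^2)$ is the modular function $j(z(t))$, so the lines $\Im t=\pm\pi/2$ are natural boundaries. These solutions are single-valued wherever they exist, and they are chaotic. Single-valuedness alone therefore does not exclude chaos. We have not decided whether isolated essential singularities, or finitely many branches, can be allowed in Theorem B. Under Kowalevski's own condition, that the only singularities in the finite plane are poles, the entropy is always zero.

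\end{document}
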